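\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ch}{\operatorname{Choi}}
\newcommand{\E}{\mathbb E}
\newcommand{\EQ}{\mathbb E_{\mathbb Q}}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\sD}{\mathsf D}
\newcommand{\sN}{\mathsf N}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title{Exponentially Slow Purification and Volume Law\\
for Stochastic Master Equations with a Fixed Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a spin chain with a fixed nearest-neighbour Hamiltonian, each site of which is monitored by homodyne detection. Under a Lie-algebraic controllability condition, we prove that if the measurement operators have a small enough self-adjoint part, then purification takes a time exponential in the length of the chain, entanglement obeys a volume law, and an extensive amount of quantum information survives the measurement. The threshold does not depend on the length. The model contains no random gates, the local dimension is arbitrary, and averages follow Born's rule. We also prove purification in logarithmic time for a strongly measured non-degenerate observable. Hence, for a single Lindblad generator, such as that of a strongly dephased transverse-field Ising chain, the phase of the detectors drives a measurement-induced phase transition.
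\end{abstract}

\section{Introduction}

\textbf{General context:} How fast does a monitored quantum system converge, and how much of that speed is visible in its average evolution? Benoist, Pellegrini and Ticozzi \cite{BPT} proved that convergence to an attractive subspace is always exponential, and that measurements can make the almost sure rate arbitrarily large while the mean rate stays the same. Exponential rates are now also known for the selection of invariant subspaces \cite{BGP} and, in the absence of dark subspaces \cite{MK}, for purification \cite{BFPP,BAGG}.

These theorems concern one fixed system, whereas state preparation and quantum memories involve many components. For such systems, physicists predict a \emph{measurement-induced phase transition} \cite{LCF,SRN,GH}. Strong monitoring should purify the state at a rate independent of the size. Below a positive threshold, interactions should hide information from the detectors: purification should take an exponentially long time, and entanglement should be extensive.

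The evidence comes from replica calculations for random circuits \cite{BCA,JYVL} and from simulations. The latter include Hamiltonian systems \cite{FA}, transitions driven by the choice of unravelling \cite{VP}, and Lyapunov spectra \cite{MH}. There are rigorous results for non-local random dynamics \cite{FHH} and for exact circuit complexity \cite{SHEF}. The closest work is that of McGinley, Ho and Malz \cite{MHM}, who proved that measuring a two-dimensional random circuit of large constant depth creates extensive entanglement. Their proof uses random gates and the strictly finite range of correlations.

A stochastic master equation (SME) with a local Hamiltonian has neither feature, and we know of no proof of the slow phase for such an equation. We give one for an open set of one-dimensional models.

\bigskip
\noindent\textbf{Dynamics of interest:} Let $q\ge2$ and $\mathcal H=(\mathbb C^q)^{\otimes N}$. The Hamiltonian is $H=\sum_{x=1}^{N-1}h_x$, with $h_x$ self-adjoint on the sites $x,x+1$. Each site $x$ carries one-site measurement operators $L_{1,x},\dots,L_{p,x}$. The quantum trajectory solves
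\begin{equation}\label{eq:SME}
\begin{split}
d\rho&=\mathcal L(\rho)\,dt+\sum_{j,x}\Big(L_{j,x}\rho+\rho L_{j,x}^*-\tr[(L_{j,x}+L_{j,x}^*)\rho]\rho\Big)dW_{j,x},\\
\mathcal L(\rho)&=-i[H,\rho]+\sum_{j,x}\Big(L_{j,x}\rho L_{j,x}^*-\tfrac12\{L_{j,x}^*L_{j,x},\rho\}\Big),
\end{split}
\end{equation}
with independent Wiener processes $W_{j,x}$. The coefficients are deterministic and constant in time. The self-adjoint part of $L_{j,x}$ is the observable being read, and its anti-self-adjoint part produces a unitary back-action.

We fix a \emph{reference model}: a self-adjoint two-site operator $h$ and self-adjoint one-site operators $B_1,\dots,B_p$. We write $B_{j,x}$ for $B_j$ at site $x$, and $H_I$ for the sum of the copies of $h$ on the bonds contained in $I\subset\mathbb Z$. Let $\mathfrak g$ be the smallest real vector space of local operators that contains the identity and all the $B_{j,x}$, and is stable under $(O,O')\mapsto i[O,O']$ and $O\mapsto i[H_{\mathbb Z},O]$.

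\begin{quote}
\textbf{Assumption C:} $\mathfrak g$ contains every self-adjoint operator on two adjacent sites.
\end{quote}

This holds for the transverse-field Ising chain with the single operator $B=\sigma^z$. If the $iB_j$ generate $\mathfrak{su}(q)$, it holds for every $h$ that is not a sum of one-site terms. Both facts are checked in Section \ref{sec:strong}.

\bigskip
\noindent\textbf{Main results:} We write $\rho_A$ for the reduced state on a set $A$ of sites. The operator, trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$.

\begin{thm}[Slow purification and volume law]\label{thm:main}
Assume \textbf{C}. There are $\epsilon_0,c,C>0$, depending only on the reference model, with the following property. Let $N\geq2$, $t\geq0$, and suppose that
\begin{equation}\label{eq:close}
\|h_x-h\|\le\epsilon_0,\qquad \|L_{j,x}+iB_j\|\le\epsilon_0\qquad\text{for all }j,x.
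\end{equation}
If $\rho(0)$ is maximally mixed, then
\begin{equation}\label{eq:slow}
\E\sqrt{\tr\rho(t)^2}\le C(1+t)e^{-cN}.
\end{equation}
For every initial state and every interval $A$,
\begin{equation}\label{eq:volume}
\E\sqrt{\tr\rho_A(t)^2}\le Ce^{-c\min(|A|,\,N-|A|,\,t)}.
\end{equation}
\end{thm}

Let $V(\rho)=1-\|\rho\|$ be the weight of $\rho$ outside its best one-dimensional subspace. By \eqref{eq:slow}, a stability estimate $\E V(\rho(t))\le Me^{-\beta t}$ can hold for all $t$ only if $\beta=O(e^{-cN}\ln(2M))$.

The von Neumann entropy and all R\'enyi entropies of $\rho_A$ are at least $-\ln\|\rho_A\|_2$, and pure states remain pure under \eqref{eq:SME}. Thus \eqref{eq:volume} gives linear growth of entanglement up to a volume law. It also gives a volume law under every invariant measure on pure states.

Slow purification has an operational meaning, anticipated in \cite{GH}.

\begin{cor}[Quantum memory]\label{cor:memory}
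Under the hypotheses of Theorem \ref{thm:main}, for each $t$ there is a deterministic subspace of dimension at least $e^{cN}$ whose states can be restored at time $t$, by a unitary depending on the measurement record, with entanglement fidelity at least $1-C(1+t)e^{-cN/2}$.
\end{cor}

The opposite regime is simpler and does not need Assumption \textbf{C}.

\begin{thm}[Fast purification]\label{thm:fast}
Let $p=1$ and $L_{1,x}=L$, where $L$ is normal and the $q$ eigenvalues of $(L+L^*)/2$ are at mutual distance at least $\gamma$. There are $\gamma_0,c,C>0$, depending only on $q$ and on a bound for the $\|h_x\|$, such that for $\gamma\ge\gamma_0$ and every initial state,
\[
\E\sqrt{1-\tr\rho(t)^2}\le CNe^{-ct},\qquad
\limsup_{t\to\infty}\frac1t\ln V(\rho(t))\le-c\quad\text{a.s.}
\]
\end{thm}

\begin{cor}[Transition at fixed mean evolution]\label{cor:transition}
Let $(h,B)$ satisfy \textbf{C}, where $B$ has simple spectrum. Take $h_x=h$ and $L_{1,x}=\sqrt\kappa\,e^{-i\theta}B$, so that $\mathcal L$ does not depend on the homodyne phase $\theta$. For every large enough $\kappa$ there are $0<\theta_1<\theta_2<\pi/2$, independent of $N$, such that the conclusions of Theorem \ref{thm:fast} hold for $\theta\in[0,\theta_1]$ and those of Theorem \ref{thm:main} hold for $\theta\in[\theta_2,\pi/2]$.
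\end{cor}

The proof of Theorem \ref{thm:main} is a Peierls argument. We split the dependence on each block of noise into its mean and its fluctuation, and group the resulting terms along a domain wall. This idea is taken from \cite{MHM}, which builds on \cite{CW,CGB}. Our work is to show that each piece of wall has a small weight, whatever the rest of the monitored chain does, although the noise is degenerate and there is no strict light cone.

Section 2 studies the averaged evolution of two copies of the reference model. Section 3 introduces the linear form of the SME and proves the estimate on pieces of wall. Section 4 contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:memory}. Section 5 treats strong monitoring and the examples.

\section{Deterministic Results--Two Copies of the Reference Model}

In Sections 2--4 we assume \textbf{C}. Constants $c,C>0$ may change from line to line. They depend only on the reference model, unless a subscript says otherwise.

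\subsection{Cutting the chain}

Let $Y_{j,x}$ be independent two-sided Brownian motions, with law $\mathbb Q$. We call their increments the \emph{noise}. For finite $I\subset\mathbb Z$, let $U_I=U_I(s,t)$ be the unitary propagator from time $s$ to time $t$ of the Stratonovich equation
\[
dU=-i\Big(H_I\,dt+\sum_{j,\,x\in I}B_{j,x}\circ dY_{j,x}\Big)U.
\]
A \emph{box} is a set $I\times[s,t]$, with $I$ an interval, together with an integer $1\le w<|I|/2$. Its \emph{margin} $M$ consists of the first $w$ and the last $w$ sites of $I$. Its \emph{interior} is $I^\circ=I\setminus M$.

In the interaction picture of the one-site propagators, $U_I$ solves a Schr\"odinger equation with continuous nearest-neighbour terms of norm $\|h\|$. The Lieb--Robinson bound \cite{LR,NSY} therefore holds pathwise. We use it in the following form: for a unitary $u$ on an end site of $I$,
\begin{equation}\label{eq:LR}
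\|U_IuU_I^*-U_MuU_M^*\|+\|U_I^*uU_I-U_M^*uU_M\|\le Ce^{C(t-s)-w}.
\end{equation}

Suppose that $I$ lies in a longer chain, and that the Hamiltonian terms on the two bonds leaving $I$ have norm at most $\|h\|+1$. Expand these terms in a fixed basis of products $u\otimes u'$ of one-site unitaries. The Dyson series in these two terms is an integral against a deterministic complex measure $\mu(d\xi)$. Here $\xi$ is a finite list of \emph{kicks}, each given by a time, a bond and a basis element, and
\begin{equation}\label{eq:mass}
\int2^{|\xi|}\,d|\mu|\le e^{C(t-s)}.
\end{equation}
For fixed $\xi$, the interval $I$ is decoupled from the rest during $[s,t]$, and each side receives its factor of each kick. We write $U_I(\xi)$ and $U_M(\xi)$ for the propagators with the kicks inserted. The next lemma is a version of the decomposition in \cite{HHKL}.

\begin{lem}\label{lem:cut}
Set $U^+(\xi)=U_M(\xi)U_M^*U_I$ and $U^-(\xi)=U_IU_M^*U_M(\xi)$. There is an integer $\nu\ge1$, depending only on the reference model, such that
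\[
\int\|U_I(\xi)-U^\pm(\xi)\|\,d|\mu|\le Ce^{\nu(t-s)-w}.
\]
For any interval $I'\supset I$, the propagator $U_{I'}$ lies within the same distance of $G^+U_I$ and of $U_IG^-$, where the unitaries $G^\pm$ act trivially on $I^\circ$ and do not depend on the noise in $I^\circ$.
\end{lem}
\begin{proof}
The operator $U_I(\xi)U_I^*$ is the ordered product of the kicks, each transported to time $t$. By \eqref{eq:LR}, it differs from $U_M(\xi)U_M^*$ by at most $C|\xi|e^{C(t-s)-w}$. Transporting to time $s$ gives the same bound for $U_I^*U_I(\xi)$. Now use \eqref{eq:mass}. Resumming the Dyson series gives the last claim, with $G^+=U_{I'\setminus I^\circ}U_M^*$ and $G^-=U_M^*U_{I'\setminus I^\circ}$.
\end{proof}

A large integer $\ell$ will be chosen later. We set
\[
R=10\nu\ell,\qquad I_k=[-kR,kR]\cap\mathbb Z.
\]
With margin width $R$, the interior of $I_k$ is $I_{k-1}$. For durations up to $9\ell$, the error in Lemma \ref{lem:cut} is then at most $Ce^{-\ell}$.

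\subsection{Hypocoercivity}

Write $\Ad U(z)=UzU^*$. A \emph{two-copy evolution} on an interval $I$ is a map
\[
\Phi=\EQ\big[\Ad(U_I\otimes U_I')\,\big|\,\text{noise outside }I^\circ\big],
\]
where $I^\circ$ is a subinterval. The two propagators use the same noise, except possibly at one \emph{split} site in $I^\circ$, where their noises are independent. We call the noise outside $I^\circ$ \emph{frozen}. All estimates will be uniform in the frozen noise. All maps are extended by the identity to an arbitrary finite-dimensional ancilla.

For self-adjoint $O$, put $\partial_O^{(1)}=-i[O\otimes1,\cdot]$, $\partial_O^{(2)}=-i[1\otimes O,\cdot]$ and $\partial_O=\partial_O^{(1)}+\partial_O^{(2)}$. These derivations are anti-self-adjoint for the Hilbert--Schmidt product. In the interaction picture of the frozen sites, $\Phi$ has generator
\[
\mathcal A_t=\partial_{H(t)}+\frac12\sum_{x\in I^\circ}\sum_{\partial\in\mathcal D_x}\partial^2.
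\]
The family $\mathcal D_x$ consists of the $\partial_{B_{j,x}}$ at an ordinary site, and of the $\partial_{B_{j,x}}^{(1)},\partial_{B_{j,x}}^{(2)}$ at the split site. The Hamiltonian $H(t)$ agrees with $H_I$ on the bonds inside $I^\circ$. The change of picture acts only outside $I^\circ$ and affects none of the norms below. A solution of $\dot z_t=\mathcal A_tz_t$ satisfies
\begin{equation}\label{eq:energy}
-\frac d{dt}\|z_t\|_2^2=\sum_{x\in I^\circ}d_x(t)^2,\qquad
d_x(t)^2:=\sum_{\partial\in\mathcal D_x}\|\partial z_t\|_2^2.
\end{equation}
The adjoint $\Phi^*$ has the same form, with time reversed and $h$ replaced by $-h$. This replacement preserves Assumption \textbf{C}.

For a set $J$ of sites, let $S_J$ be the swap of the two copies on $J$. For independent Haar unitaries $g,g'$ on $J$, define
\[
\T_J=\E\Ad(g\otimes g),\qquad \Delta_J=\E\Ad(g\otimes g'),\qquad \T_x=\T_{\{x,x+1\}}.
\]
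These are orthogonal projections. On the factor $J$, the range of $\T_J$ is spanned by $1$ and $S_J$, and that of $\Delta_J$ by $1$. The first part of the next lemma is a known spectral gap for random circuits (see \cite{BHH,NVH}). We include its short proof.

\begin{lem}\label{lem:gap}
Let $J$ be an interval of at least two sites, and let $x$ run over its bonds. Then $1-\T_J\le5\sum_x(1-\T_x)$. Moreover, for any $x_0\in J$,
\begin{equation}\label{eq:pin}
\|(1-\Delta_J)z\|_2^2\le C\sum_x\|(1-\T_x)z\|_2^2+C\sum_j\|\partial_{B_{j,x_0}}^{(1)}z\|_2^2 .
\end{equation}
\end{lem}
\begin{proof}
The one-site projections $\T_{\{y\}}$ commute with each other and with each $\T_x$, and they dominate $\T_x$ when $y\in\{x,x+1\}$. So $\sum_x(1-\T_x)\ge1$ on the orthogonal complement of their common range. That range has basis $(S_\Sigma)_{\Sigma\subset J}$. The map $\T_x$ fixes $S_\Sigma$ unless $\Sigma$ contains exactly one of $x,x+1$, in which case
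\[
\T_xS_\Sigma=\frac q{q^2+1}\big(S_{\Sigma\cup\{x,x+1\}}+S_{\Sigma\setminus\{x,x+1\}}\big).
\]
Since $2q/(q^2+1)\le4/5$, Gershgorin's theorem shows that the eigenvalues of $\sum_x(1-\T_x)$ on the quotient by $\operatorname{span}(1,S_J)$ are at least $1/5$. This proves the first claim.

By \textbf{C}, some $B_j$ is not scalar. For $\partial=\partial_{B_{j,x_0}}^{(1)}$, the ratio $\|\partial S_J\|_2/\|S_J\|_2$ is positive and independent of $J$, while $\partial1=0$. Hence
\[
\|(\T_J-\Delta_J)z\|_2\le C\|\partial\T_Jz\|_2\le C\|\partial z\|_2+C\|(1-\T_J)z\|_2,
\]
and \eqref{eq:pin} follows.
\end{proof}

The dissipation \eqref{eq:energy} involves only the one-site operators $B_j$. We now transfer it to all two-site operators through commutators, in the spirit of \cite{Villani}. For a solution on $[0,\tau]$ with $\|z_0\|_2\le1$, put
\[
e_x(t)=\|(1-\T_x)z_t\|_2,\qquad |f|_\lambda^2=\int_0^\tau e^{\lambda t}f(t)^2\,dt.
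\]

\begin{lem}\label{lem:hypo}
There is $r$ such that, for every $\eta\in(0,1)$, there is $C_\eta$ for which
\begin{equation}\label{eq:hypo}
|e_x|_\lambda^2\le C_\eta\sum_{|y-x|\le r}|d_y|_\lambda^2+\eta\sum_{|y-x|\le r}|e_y|_\lambda^2+\eta
\end{equation}
whenever $\tau>0$, $\lambda\in[0,1]$ and $[x-r,x+r+1]\subset I^\circ$.
\end{lem}
\begin{proof}
For a local self-adjoint $O$, let $O_x$ be its translate by $x$ and let $n_O(t)=\|\partial_{O_x}z_t\|_2$. Call $O$ \emph{controlled} if the statement holds with $n_O$ in place of $e_x$ on the left, for some $r$ depending on $O$. The identity and the $B_{j,y}$ are controlled. Linear combinations and commutators of controlled operators are controlled, since $n_{i[O,O']}\le C_{O,O'}(n_O+n_{O'})$.

Let $O$ be controlled and $O'=i[H_{\mathbb Z},O]$. In this paragraph constants may depend on $O$, and $y$ runs over a bounded neighbourhood of $x$. Put
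\[
a=\partial_{O_x},\qquad a'=[a,\mathcal A_t],\qquad a''=[a',\mathcal A_t].
\]
These maps are local, and independent of $t$ if $x$ is far enough inside $I^\circ$. Up to sign, $a'$ is $\partial_{O'_x}$ plus boundedly many terms $\frac12(a\partial^2-\partial^2a)$ with $\partial\in\mathcal D_y$. The map $a''$ is a sum of boundedly many products of local derivations. We estimate the rightmost factor of each product by $d_y$ if it belongs to $\mathcal D_y$. Otherwise we use Lemma \ref{lem:gap} and the identity $\partial_P\T_J=0$, valid for $P$ supported in $J$. This gives
\[
n_{O'}\le\|a'z_t\|_2+Cn_O+C\sum_yd_y,\qquad \|a''z_t\|_2\le C\sum_y(d_y+e_y).
\]
Let $\Phi(u,t)$ be the evolution from time $u$ to time $t$, a contraction for $\|\cdot\|_2$. The first two derivatives of $u\mapsto\Phi(u,t)az_u$ are $\Phi(u,t)a'z_u$ and $\Phi(u,t)a''z_u$. For $s\in(0,1)$ and $t\ge s$, Taylor's formula at $u=t$ gives
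\[
\|a'z_t\|_2\le\frac{n_O(t)+n_O(t-s)}s+\int_{t-s}^t\|a''z_u\|_2\,du.
\]
For $t<s$ we use $n_{O'}\le C$. Therefore
\[
|n_{O'}|_\lambda^2\le Cs^{-2}|n_O|_\lambda^2+C\sum_y|d_y|_\lambda^2+Cs^2\sum_y|e_y|_\lambda^2+Cs.
\]
Choose $s$ small in terms of $\eta$, and then use the estimate for $O$ with a parameter much smaller than $\eta s^2$. This shows that $O'$ is controlled.

Thus every element of $\mathfrak g$ is controlled. Let $O$ run over a basis of the self-adjoint operators on $\{0,1\}$. The common kernel of the $\partial_{O_x}$ is the range of $\T_x$, so $e_x^2\le C\sum_On_O^2$. Assumption \textbf{C} concludes the proof.
\end{proof}

\subsection{Decay and smoothing}

We write $\|\cdot\|_{2\to2}$ for the norm of a map acting on Hilbert--Schmidt operators. The first consequence of Lemma \ref{lem:hypo} is that one split site decorrelates the two copies on a whole interval.

\begin{prop}\label{prop:decay}
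Let $\Phi$ be a two-copy evolution of duration $\ell$ on $I_5$, with $I^\circ=I_4$ and a split site in $I_1$. Then
\[
\|\Phi(1-\Delta_{I_2})\|_{2\to2}+\|(1-\Delta_{I_2})\Phi\|_{2\to2}\le Ce^{-c\ell}.
\]
\end{prop}
\begin{proof}
Let $\|z_0\|_2\le1$ and $\Delta_{I_2}z_0=0$. By Lemma \ref{lem:cut}, the propagator of each copy is within $Ce^{-\ell}$ of an operator $U_{I_3}G^-$. The projection $\Delta_{I_3}$ absorbs the first factor, and conjugation by the second commutes with $\Delta_{I_2}$. Hence $\|\Delta_{I_3}z_t\|_2\le Ce^{-\ell}$ for $t\le\ell$.

Let $Z=\int_0^\ell e^{\lambda t}\|z_t\|_2^2\,dt$. Multiply \eqref{eq:hypo} by $\omega_x=e^{-\operatorname{dist}(x,I_3)}$ and sum over the bonds of $I_5$. Where \eqref{eq:hypo} does not apply, use $\omega_x|e_x|_\lambda^2\le Ce^{-R}\ell e^\ell\le C$. For a small fixed $\eta$, the terms $|e_y|_\lambda^2$ can be absorbed on the left. We get
\[
\sum_x\omega_x|e_x|_\lambda^2\le C\sum_y|d_y|_\lambda^2+C\ell.
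\]
Integration by parts in \eqref{eq:energy} gives $\sum_y|d_y|_\lambda^2\le1+\lambda Z$. Now \eqref{eq:pin}, with $J=I_3$ and $x_0$ the split site, yields $Z\le C\ell+C\lambda Z$. For a small fixed $\lambda>0$ we obtain $Z\le C\ell$. Since $\|z_t\|_2$ is non-increasing, $\|z_\ell\|_2^2\le C\ell e^{-\lambda\ell}$.

The same argument applies to $\Phi^*$, using $G^+$ in place of $G^-$, and gives the second bound.
\end{proof}

We shall need to pass from $\|\cdot\|_{2\to2}$ to other norms. A direct comparison costs a power of the dimension, which would destroy the gain $e^{-c\ell}$. The next proposition shows that a thin layer of evolution reduces this cost to an arbitrarily small power.

Let $I$ have $n$ sites and let $\delta\in(0,1/4)$. A \emph{$\delta$-layer} is a two-copy evolution on $I$, without split site, with frozen margin of width $w=\lfloor\delta n\rfloor$ and duration $\tau=w/(4\nu)$. For a Hermiticity-preserving map $\M$, the diamond norm $\|\M\|_\diamond$ is the supremum of $\|\M\phi\|_1$ over pure states $\phi$ of system and ancilla. We put $\Ch(\M)=\M\Omega$, where $\Omega=\sum_{a,b}|aa\rangle\langle bb|$.

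\begin{prop}\label{prop:smooth}
Let $n\ge n_0(\delta)$, let $\Phi,\Phi'$ be $\delta$-layers, and let $\M$ be a Hermiticity-preserving map on two copies of $I$. Then, with $C$ independent of $\delta$,
\begin{align}
\|\M\Phi\|_\diamond&\le e^{C\delta n}\|\M\|_{2\to2},\label{eq:s1}\\
q^{2n}\|\Ch(\Phi'\Phi\M)\|&\le e^{C\delta n}\|\M\|_\diamond.\label{eq:s2}
\end{align}
\end{prop}
\begin{proof}
Write $\Delta=\Delta_I$. We first show that, with $\chi=e^{C\delta n}$,
\begin{equation}\label{eq:s0}
\|\Phi z\|_2\le\chi\|\Delta z\|_2\qquad\text{for every }z\ge0.
\end{equation}
Sum \eqref{eq:hypo} over $x$, on the time interval $[0,1]$ and with $\lambda=0$. For $\|z_0\|_2=1$ we have $e_y\le1$ and $\sum_y|d_y|_0^2\le1$, so the sum is at most $C_\eta+C\eta n$. As $\eta$ is arbitrary,
\begin{equation}\label{eq:on}
\int_0^1\sum_{x,x+1\in I^\circ}e_x(t)^2\,dt\le o(n)\|z_0\|_2^2.
\end{equation}
Tile $I^\circ$ by intervals $J$ of $m=\lceil1/\delta\rceil$ sites, leaving out fewer than $m$ sites, and put $\mathcal N=\sum_J(1-\T_J)$. Write $\preceq$ for the completely positive order. Comparing Choi matrices gives $\T_J\preceq4\Delta_J$ and $\mathrm{id}_J\preceq q^{4|J|}\Delta_J$. Therefore
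\[
q^{-4m\mathcal N}=\prod_J\big(q^{-4m}\,\mathrm{id}+(1-q^{-4m})\T_J\big)\preceq5^{n/m}q^{4(2w+m)}\Delta.
\]
For $k=\delta n/m$, spectral calculus gives $1\le q^{4m(k-\mathcal N)}+\mathcal N/k$. Start from $z_0=z\ge0$. Then $z_t\ge0$ and $\Delta z_t=\Delta z$. With Lemma \ref{lem:gap}, we obtain for large $n$
\[
\|z_t\|_2^2\le e^{C\delta n}\|\Delta z\|_2^2+\frac{5m}{\delta n}\sum_{x,x+1\in I^\circ}e_x(t)^2.
\]
Integrating over $[0,1]$ and using \eqref{eq:on}, we find $\|z_1\|_2^2\le e^{C\delta n}\|\Delta z\|_2^2+o(1)\|z_0\|_2^2$. Iterate this $\lfloor\tau\rfloor$ times. Since $\|z_0\|_2^2\le q^{4n}\|\Delta z\|_2^2$ and $\tau$ grows linearly in $n$, we get \eqref{eq:s0}. The same proof applies to adjoints of layers.

Let $\phi$ be a pure state with ancilla marginal $\sigma$. We may take the ancilla of dimension $q^{2n}$ and, by density, $\sigma$ invertible. The positive operators $z=\sigma^{-1/4}\phi\,\sigma^{-1/4}$ and $z'=\sigma^{1/4}\Omega\,\sigma^{1/4}$ both have ancilla marginal $\sigma^{1/2}$, so $\|\Delta z\|_2=\|\Delta z'\|_2=q^{-n}$. By H\"older's inequality,
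\[
\|\M\Phi\phi\|_1=\|\sigma^{1/4}(\M\Phi z)\sigma^{1/4}\|_1\le q^n\|\M\Phi z\|_2\le\chi\|\M\|_{2\to2},
\]
which is \eqref{eq:s1}. Next,
\[
\tr[\phi\,\Phi'\Phi\Omega]=\langle\Phi'^*z,\Phi z'\rangle\le\chi^2q^{-2n}.
\]
This means that $\Phi'\Phi\preceq\chi^2\Delta$. Taking adjoints, $(\Phi'\Phi)^*\phi=\chi^2q^{-2n}\sigma^{1/2}P\sigma^{1/2}$ for some $0\le P\le1$. Since $\sigma^{1/2}\Omega\sigma^{1/2}$ is a pure state,
\[
|\tr[\phi\,\Ch(\Phi'\Phi\M)]|\le\chi^2q^{-2n}\|\M(\sigma^{1/2}\Omega\sigma^{1/2})\|_1\le\chi^2q^{-2n}\|\M\|_\diamond.
\]
This proves \eqref{eq:s2}.
\end{proof}

\section{Local Estimates for Quantum Stochastic Master Equations}

\subsection{Reference probability and linear equation}

On the space carrying the noise, let
\[
dK=\Big(-iH-\frac12\sum_{j,x}L_{j,x}^*L_{j,x}\Big)K\,dt+\sum_{j,x}L_{j,x}K\,dY_{j,x},\qquad K(0)=1,
\]
and put $\Psi(t)=K(t)\sqrt{\rho(0)}$. We use two standard facts \cite{BG}. The process $K^*K$ is a $\mathbb Q$-martingale. Under $d\mathbb P=\|\Psi(t)\|_2^2\,d\mathbb Q$, the process $\Psi\Psi^*/\|\Psi\|_2^2$ has, up to time $t$, the law of the solution of \eqref{eq:SME}. In the interaction picture of the one-site propagators, $K$ solves an ordinary differential equation, so all Dyson series below converge pathwise.

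Fix $t$ and an interval $A$, possibly the whole chain. We extend the evolution in two ways.
\begin{itemize}
\item After time $t$, we run the reference model with the bonds between $A$ and its complement \emph{deleted}, up to time $t+10\ell$.
\item If $\rho(0)$ is maximally mixed, we start at time $-5\ell$ and run the reference model up to time $0$.
\end{itemize}
From now on $\Psi$ is the output of the extended evolution, and $F=\tr_{A^c}\Psi\Psi^*$. The extensions only conjugate $F$ by a unitary on $A$. With $\nn{\cdot}=\EQ\|\cdot\|_2$, we thus have
\begin{equation}\label{eq:F}
\E\sqrt{\tr\rho_A(t)^2}=\nn F.
\end{equation}
Note that $F$ depends neither on the noise before time $0$ nor on the noise in $A^c$ after time $t$.

For a finite union $b$ of sets of the form $\{x\}\times[s,s']$, let $\sD_b$ be integration over the noise in $b$, and let $\sN_b=1-\sD_b$. These are commuting idempotents. Their norms for $\nn\cdot$ are at most $1$ and $2$ respectively. A \emph{pair} is a space-time translate of $(b,b')$, where
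\[
b=\{0\}\times[0,2\ell],\qquad b'=\{x_0\}\times[-\ell,0]\ \text{ or }\ \{x_0\}\times[2\ell,3\ell],\qquad |x_0|\le\ell.
\]
Its \emph{region} is the same translate of $I_7\times[-2\ell,4\ell]$.

\subsection{One pair in the reference model}

For $\beta=b'$ or $\beta=b\cup b'$, put
\[
\Phi_s^\beta=\EQ\big[(\sD_\beta\Ad U_{I_6}(-2\ell,s))^{\otimes2}\,\big|\,\text{noise outside }I_5\big].
\]
This is a composition of two-copy evolutions in which the copies have independent noises exactly on $\beta$.

\begin{lem}\label{lem:pair}
There is $c_1>0$ such that, for large $\ell$,
\begin{equation}\label{eq:pair}
\|\Phi_{3\ell}^{b'}-\Phi_{3\ell}^{b\cup b'}\|_\diamond\le e^{-c_1\ell}.
\end{equation}
For $b'=\{0\}\times[-\ell,0]$, we also have
\begin{equation}\label{eq:swap}
\|(\Phi_0^{b'})^*S_{I_6}\|\le e^{-c_1\ell}.
\end{equation}
\end{lem}
\begin{proof}
First work on $I_5\times[-\ell,3\ell]$, with the noise outside $I_4$ frozen. Let $\M$ be the analogue, on this box, of the difference in \eqref{eq:pair}. It factorizes over the windows $[-\ell,0]$, $[0,2\ell]$ and $[2\ell,3\ell]$. The outer factors are contractions, and one of them has a split site, so that Proposition \ref{prop:decay} applies to it. The middle factor $\M_0$ is the difference between the evolutions without and with a split at site $0$.

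Apply Lemma \ref{lem:cut} to $I_2$ in the middle window. The unitaries $G^\pm$ do not involve the noise at site $0$, and $\Delta_{I_2}$ absorbs $U_{I_2}$ in each copy. So $\M_0\Delta_{I_2}$ and $\Delta_{I_2}\M_0$ have norm at most $Ce^{-\ell}$. Inserting $\Delta_{I_2}+(1-\Delta_{I_2})$ between $\M_0$ and the split factor, we get
\[
\|\M\|_{2\to2}\le Ce^{-c\ell}.
\]

Let $w,\tau$ be the width and duration of a $\delta$-layer on $I_5$, with $\delta$ so small that $\tau\le\ell$. Apply Lemma \ref{lem:cut} to $I_5$ twice: with margin width $R$ on $[-\ell,3\ell]$, and with margin width $w$ on $[-\ell-\tau,-\ell]$. This gives
\[
U_{I_6}(-2\ell,3\ell)=G_2\,U_{I_5}(-\ell-\tau,3\ell)\,G_1+O(e^{-\ell}+e^{-w/2}),
\]
where the unitaries $G_1,G_2$ do not depend on the noise in the interiors of these two boxes. Freeze all other noise. By convexity and \eqref{eq:s1}, the left side of \eqref{eq:pair} is at most
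\[
Ce^{C\delta|I_5|-c\ell}+Ce^{-\ell}+Ce^{-w/2}.
\]
Since $|I_5|\le C\ell$, a small fixed $\delta$ proves \eqref{eq:pair}.

Now stop at time $0$. The unitary $G_2$ acts trivially on $I_4$, so the same argument and Proposition \ref{prop:decay} give $\|(1-\Delta_{I_2})\Phi_0^{b'}\|_\diamond\le Ce^{-c\ell}$. Since $\|\Delta_{I_2}S_{I_6}\|=q^{-|I_2|}$, duality gives \eqref{eq:swap}.
\end{proof}

\subsection{Many pairs in the monitored chain}

The next proposition is the central estimate. It is uniform in the length of the chain and in time, although the monitored propagator is not globally close to a unitary one.

\begin{prop}\label{prop:product}
For every $\eta>0$ there are $\ell$ and $\epsilon_0\in(0,1]$ such that \eqref{eq:close} implies the following, for all $N,t,A$ and $m$.
\begin{enumerate}
\item Let $(b_i,b_i')$, $1\le i\le m$, be pairs whose regions are disjoint, lie in the space-time domain of the extended evolution, and contain no deleted bond. Then $\nn{\prod_i\sN_{b_i}\sD_{b_i'}F}\le\eta^m$.
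\item Let $b_i'=\{x_i\}\times[s-\ell,s]$, $1\le i\le m$, where $t+2\ell\le s\le t+10\ell$ and the intervals $x_i+I_7$ are disjoint subsets of $A$. Then $\nn{\prod_i\sD_{b_i'}F}\le\eta^m$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $n=|I_6|$. Fix $\delta$, independently of $\ell$, so small that the factor in \eqref{eq:s2} is at most $e^{c_1\ell/2}$ and a $\delta$-layer on $I_6$ has duration $\tau\le\ell/2$. Let $w$ be its margin width. Steps 1--3 prove the first assertion.

\emph{Step 1: expansion.} In each region place two boxes: a lower box $I_6\times[-2\ell,3\ell]$ of margin width $R$, and an upper box $I_6\times[3\ell,3\ell+2\tau]$ of margin width $w$. Take the Dyson series in the bonds leaving all these boxes. For fixed kicks, $\Psi$ is multilinear in the kicked propagators $K_{I_6}(\xi)$ of the boxes. Write
\[
K_{I_6}(\xi)=U^\mp(\xi)+E(\xi),
\]
with $U^-$ in lower boxes and $U^+$ in upper boxes. We call these the main term and the error term. Unitary kicks preserve $\|\cdot\|_2$, so It\^o's formula and Gronwall's lemma give $\EQ\|K_{I_6}(\xi)-U_{I_6}(\xi)\|_2^2\le C_\ell\epsilon_0^2$ uniformly in $\xi$. With Lemma \ref{lem:cut},
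\begin{equation}\label{eq:zeta}
\int\big(\EQ\|E(\xi)\|^2\big)^{1/2}d|\mu|\le\zeta:=Ce^{-\ell}+Ce^{-w/2}+C_\ell\epsilon_0.
\end{equation}
If both boxes of a region carry main terms, their product is
\begin{equation}\label{eq:T}
U_{M'}(\xi')U_{M'}^*\;T\;U_M^*U_M(\xi),\qquad T=U_{I_6}(-2\ell,3\ell+2\tau),
\end{equation}
where $M,M'$ are the two margins. The noise in the two interiors then enters only through $T$.

\emph{Step 2: normalization.} Let $\Psi'$ be a term of this expansion, integrated over the kicks, with $k$ error boxes. We claim that
\begin{equation}\label{eq:norm}
\EQ\|\Psi'\|_2^2\le\zeta^{2k},
\end{equation}
even if some of the operators $T$ in \eqref{eq:T} are replaced by arbitrary fixed unitaries.

Condition on the noise in all boxes, fix the kicks of the error boxes, and resum the Dyson series of the main boxes. A main box then consists of a fixed unitary at its initial or final time, together with an evolution in which its interior is idle, while its margins undergo prescribed one-site rotations and interact through Hamiltonian terms. An error box applies $E(\xi)$ to sites that are decoupled from the rest. Between these instantaneous operations, the squared norm is a martingale in the remaining noise. Its conditional mean is therefore at most the product of the $\|E(\xi)\|^2$. Independence of the boxes, Minkowski's inequality and \eqref{eq:zeta} give \eqref{eq:norm}.

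\emph{Step 3: second moment.} Expand both factors of $\Psi\Psi^*$. Each region involves four choices between a main term and an error term. Consider a term $F'=\tr_{A^c}\Psi'\Psi''^*$ with $k$ errors in total. Call a region \emph{clean} if its four choices are main terms, and let $m'$ be the number of clean regions. In each other region we remove $\sN_{b_i}\sD_{b_i'}$, at the cost of a factor $2$.

Condition on all noise outside the interiors of the boxes of clean regions, and write $\E'$ for the remaining expectation. View operators as vectors in Hilbert--Schmidt space. With $i$ running over clean regions,
\[
\Psi'=\Lambda'\bigotimes_iq^{n/2}|T_i\rangle,\qquad
\Psi''=\Lambda''\bigotimes_iq^{n/2}|T_i\rangle,
\]
where the linear maps $\Lambda',\Lambda''$ are fixed by the conditioning. Put $X_i=\sN_{b_i}\sD_{b_i'}\big(q^n|T_i\rangle\langle T_i|\big)$. These operators are self-adjoint and conditionally independent. Since $\sD_{b'}$ and $\sD_{b\cup b'}$ are nested conditional expectations,
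\[
\E'[X_i\otimes X_i]=q^{2n}\Ch\big(\Phi'\Phi(\Phi_{3\ell}^{b'}-\Phi_{3\ell}^{b\cup b'})\big),
\]
where $\Phi,\Phi'$ are the two $\delta$-layers that make up the upper box. By \eqref{eq:s2} and \eqref{eq:pair}, this operator has norm at most $e^{-c_1\ell/2}$.

Let $X=\bigotimes_iX_i$. The operator $F''=\prod_i\sN_{b_i}\sD_{b_i'}F'$ is the partial trace of $\Lambda'X\Lambda''^*$ onto the output sites in $A$. Hence, by H\"older's inequality,
\begin{align*}
\E'\|F''\|_2^2&=\tr\big[S_A(\Lambda'\otimes\Lambda'')\,\E'[X\otimes X]\,(\Lambda''\otimes\Lambda')^*\big]\\
&\le e^{-c_1\ell m'/2}\|\Lambda'\|_2^2\|\Lambda''\|_2^2.
\end{align*}
For a Haar unitary $g$ on $I_6$, the mean of $q^n|g\rangle\langle g|$ is the identity. So $\|\Lambda'\|_2^2$ is the mean of $\|\Psi'\|_2^2$ when the $T_i$ are replaced by independent Haar unitaries, and likewise for $\Lambda''$. By \eqref{eq:norm} and the Cauchy--Schwarz inequality, $\nn{F''}\le e^{-c_1\ell m'/4}\zeta^k$. Summing over all terms,
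\[
\nn{\textstyle\prod_{i=1}^m\sN_{b_i}\sD_{b_i'}F}\le\Big(e^{-c_1\ell/4}+2\big((1+\zeta)^4-1\big)\Big)^m.
\]
Choose $\ell$ large, and then $\epsilon_0$ small.

\emph{Step 4: the second assertion.} The evolution after time $s$ does not change the norm to be estimated. We may thus take $F=U_A\varrho\,U_A^*$, where $U_A=U_A(s-2\ell,s)$, the operator $\varrho\ge0$ depends on earlier noise, and $\EQ\tr\varrho=1$. Expand as in Step 1, using the boxes $(x_i+I_6)\times[s-2\ell,s]$, margin width $R$, and main terms $U^+$. In a given term, remove $\sD_{b_i'}$ from the boxes that are not clean, fix the kicks of the errors, and resum the others. Up to unitaries on the left and on the right, the term becomes
\[
\Big(\bigotimes_{i\text{ clean}}\sD_{b_i'}\Ad U_{x_i+I_6}\Big)\varrho'.
\]
Here $\varrho'$ does not depend on the noise in the clean boxes, and $\|\varrho'\|_1$ is at most $\tr\varrho$ times the product of the norms of the errors. Apply the identity $\|z\|_2^2=\tr[S_A(z\otimes z^*)]$ and average over the noise in the clean interiors. By \eqref{eq:swap}, the mean squared norm of the term is at most $e^{-c_1\ell m'}\|\varrho'\|_1^2$. Summing as before gives the bound $(e^{-c_1\ell/2}+2\zeta+\zeta^2)^m$.
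\end{proof}

\section{Slow purification and volume law}

\subsection{Preliminaries}

Consider a triangulated disc whose vertices are given one of two colours. An \emph{interface} $\Gamma$ of length $r$ is a sequence of $r\geq2$ distinct edges, with a colouring of their endpoints, such that each edge has two different colours, consecutive edges lie in a common triangle, and the first and last edges lie on the boundary. It involves at most $r+1$ vertices. At most $2^r$ interfaces of length $r$ start at a given edge. For a colouring $\sigma$ of the disc, let $1_\Gamma(\sigma)$ indicate that $\sigma$ extends the colouring of $\Gamma$.

\begin{lem}\label{lem:interface}
Let $\alpha$ be a boundary arc whose endpoints have prescribed, different colours. There are signs $s(\Gamma)=\pm1$ such that every colouring with these endpoint colours satisfies
\[
1=\sum_\Gamma s(\Gamma)1_\Gamma(\sigma),
\]
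where the sum runs over the interfaces that start in $\alpha$ and end outside $\alpha$.
\end{lem}
\begin{proof}
Each triangle has zero or two bicoloured edges, so each bicoloured boundary edge starts exactly one interface of $\sigma$. Give a bicoloured edge of $\alpha$ the sign $+1$ if its colours appear along $\alpha$ in the same order as those of the endpoints, and $-1$ otherwise. These signs add up to $1$. An interface keeps the same colour on its left, so if both its ends lie in $\alpha$ they have opposite signs. Let $s(\Gamma)$ be the sign of the first edge.
\end{proof}

We use the triangular lattice with vertices $(i,j)\in\mathbb Z^2$, $i+j$ even, in which $(i,j)$ is adjacent to $(i\pm1,j\pm1)$ and to $(i,j\pm2)$. We keep the vertices with
\[
i\ell+I_7\subset[1,N],\qquad j_-\le j\le j_++2,\qquad j_+=\lceil t/\ell\rceil+1,
\]
where $j_-$ is specified in the next two subsections. The highest vertex of each column is a \emph{ghost}. It has colour $\sN$ if $i\ell\in A$ and colour $\sD$ otherwise. Every other vertex stands for the \emph{block} $b=\{i\ell\}\times[j\ell,(j+2)\ell]$.

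For an interface $\Gamma$, let $\Pi_\Gamma$ be the product of the operators $\sN_b$ or $\sD_b$ prescribed by its colours on its blocks. Expand $F=\prod_b(\sD_b+\sN_b)F$ as a sum over colourings, and insert Lemma \ref{lem:interface}. For each $\Gamma$, the sum over the colours of the other blocks gives back the identity. So
\begin{equation}\label{eq:expansion}
F=\sum_\Gamma s(\Gamma)\Pi_\Gamma F.
\end{equation}

\begin{lem}\label{lem:peierls}
One can choose $\ell$, $\epsilon_0$ and $r_1$, depending only on the reference model, such that the following holds. Suppose that the extended evolution starts no later than $(j_--2)\ell$. For $r_0\ge r_1$, the sum of $\nn{\Pi_\Gamma F}$ over the interfaces of length at least $r_0$ with a given first edge is at most $4\cdot2^{-r_0}$.
\end{lem}
\begin{proof}
Let $\Gamma$ have length $r$. Discard its edges that have a vertex $(i,j)$ with $j\ge j_+-8$ and $i\ell$ within distance $8R$ of a deleted bond. Their number is bounded independently of $\ell$. The remaining edges are of three kinds.

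\emph{Two blocks.} Let $b$ be the one coloured $\sN$. Because the columns are staggered, the other block contains a half $b'$ that lies just before or just after $b$ in time. Then $(b,b')$ is a pair, its region is allowed in the first part of Proposition \ref{prop:product}, and $\Pi_\Gamma=\Pi_\Gamma\sN_b\sD_{b'}$.

\emph{A ghost $\sN$ and a block $\sD$.} The block contains $b'=\{i\ell\}\times[j_+\ell,(j_++1)\ell]$, which is allowed in the second part of Proposition \ref{prop:product}, and $\Pi_\Gamma=\Pi_\Gamma\sD_{b'}$.

\emph{A ghost $\sD$ and a block $\sN$.} The block lies in $A^c$ after time $t$, so $\Pi_\Gamma F=0$.

We may assume that the third kind does not occur. The ratio $R/\ell$ does not depend on $\ell$. So there are $r_1$ and $C_1$, independent of $\ell$, such that for $r\ge r_1$ we can select at least $r/C_1$ edges of a single kind that meet the disjointness condition of Proposition \ref{prop:product}. Apply that proposition with $\eta=8^{-C_1}$. Since $\Pi_\Gamma$ has norm at most $2^{r+1}$, we get $\nn{\Pi_\Gamma F}\le2^{r+1}8^{-r}$. Multiply by $2^r$ and sum over $r\ge r_0$.
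\end{proof}

From now on $\ell$ and $\epsilon_0$ are fixed.

\subsection{Theorem \ref{thm:main} Equation \eqref{eq:slow} proof}

We may assume that $N$ is large. Let $A$ be the whole chain and $j_-=-3$. The lowest block $b$ of each column lies before time $0$, so $\sD_bF=F$. We may therefore fix the colour $\sD$ on the bottom side of the array when deriving \eqref{eq:expansion}. The top side has colour $\sN$.

Let $\alpha$ be the left side. It has at most $C(1+t)$ edges. The top and bottom sides have no bicoloured edge, so every interface in \eqref{eq:expansion} ends on the right side and has length at least $N/\ell-C$. Lemma \ref{lem:peierls} and \eqref{eq:F} give \eqref{eq:slow}.\hfill\qed

\subsection{Theorem \ref{thm:main} Equation \eqref{eq:volume} proof}

We may assume that $\min(|A|,N-|A|,t)$ is large. Take $j_-=2$, and fix no colours other than those of the ghosts. Consider the end of $A$ that borders the longer component of $A^c$. Let $\alpha$ be the single top edge at which the ghost colour changes at this end.

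An interface starting at $\alpha$ ends at the other change of ghost colour, on a lateral side, or on the bottom side. In each case its length is at least $c\min(|A|,N-|A|,t)-C$. Lemma \ref{lem:peierls} and \eqref{eq:F} give \eqref{eq:volume}.\hfill\qed

\subsection{Corollary \ref{cor:memory} proof}

This is a standard random coding argument; compare \cite{HHWY,MHM}. Let $d=q^N$, $K=K(t)$ and $m=\tr(K^*K)/d$. Then $\EQ m=1$, and \eqref{eq:slow} says that
\[
\varepsilon:=\frac1d\,\EQ\|K^*K\|_2\le C(1+t)e^{-cN}.
\]
For $k\le d$, let $\iota:\mathbb C^k\to\mathcal H$ be a Haar-distributed isometry, and put $G=\iota^*K^*K\iota$. The second moment formula for Haar measure gives
\[
\E_\iota\|G-m\|_2^2=\frac{k^2-k/d}{d^2-1}\|K^*K-m\|_2^2\le\frac{k^2}{d^2}\|K^*K\|_2^2.
\]
So some fixed $\iota$ satisfies $\EQ\|G-m\|_1/k\le\sqrt k\,\varepsilon$. By polar decomposition, a unitary depending on the record turns $K\iota$ into $\iota\sqrt G$. The entanglement fidelity is then $f=\EQ(\tr\sqrt G/k)^2$. Use the Cauchy--Schwarz inequality, the identity $\EQ G=1$, and the bound $2\sqrt{mg}\ge m+g-|m-g|$ for each eigenvalue $g$ of $G$. We find
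\[
\sqrt f\ge\frac1k\,\EQ\big[\sqrt m\,\tr\sqrt G\big]\ge1-\frac12\sqrt k\,\varepsilon.
\]
Thus $f\ge1-\sqrt k\,\varepsilon$. We may assume $c\le\ln q$, and take $k=\lceil e^{cN}\rceil$.\hfill\qed

\section{Strong monitoring and consequences}\label{sec:strong}

We now prove Theorem \ref{thm:fast}. As in \cite{BFPP}, purification is measured by the antisymmetric part of $K\otimes K$. To control it uniformly in the length of the chain, we use Lemma \ref{lem:interface} again.

\begin{proof}[Proof of Theorem \ref{thm:fast}]
Fix $\tau\in(0,1)$ and first let $t=k_+\tau$, with $k_+\geq2$ an integer. Constants are independent of $\tau$ and $\gamma$ until these are chosen. Put $\Sigma_x=S_{\{1,\dots,x\}}$ for $0\le x\le N$. With $\Psi=\Psi(t)$,
\begin{equation}\label{eq:wedge}
\E\sqrt{1-\tr\rho(t)^2}=\sqrt2\,\EQ\big\|\tfrac12(1-\Sigma_N)(\Psi\otimes\Psi)\big\|_2.
\end{equation}
At each time $k\tau$, $0\le k\le k_+$, insert in $K\otimes K$ the joint spectral resolution of the commuting involutions $\Sigma_x$. This produces colours $\sigma_{x,k}=\pm1$. We have $\sigma_{0,k}=1$ and, since $\Sigma_N$ is conserved, $\sigma_{N,k}=-1$. Triangulate the grid by adding a diagonal to each square, and apply Lemma \ref{lem:interface} to the top side. The operator in \eqref{eq:wedge} becomes a signed sum over interfaces from top to bottom. They have length $r\ge k_+$ and $N$ possible first edges.

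Fix such an interface $\Gamma$. Prescribing its colours amounts to prescribing one colour in the top row, and the products of colours along the horizontal and vertical edges of the triangles it traverses. The first constraint and the factor $\frac12(1-\Sigma_N)$ are projections at the final time, and we drop them. The other constraints are local.
\begin{itemize}
\item The horizontal edge $\{(x-1,k),(x,k)\}$ inserts $\frac12(1\pm S_{\{x\}})$ at time $k\tau$.
\item The only term of the doubled evolution that may fail to commute with $\Sigma_x$ is $h_x\otimes1+1\otimes h_x$. Split it as $h^++h^-$, where $h^+$ commutes and $h^-$ anticommutes with $S_{\{x\}}$. The vertical edge $\{(x,k),(x,k+1)\}$ fixes the parity of the number of factors $h^-$ in the Dyson series of this term on $[k\tau,(k+1)\tau]$.
\end{itemize}
Take this Dyson series for every vertex $(x,k)$ of $\Gamma$ with $0<x<N$ and $k<k_+$. Expand each inserted operator in products $u\otimes u'$ of local unitaries, one on each copy. The total mass of the coefficients is at most $C^r$. Each term is a product $\Psi'\otimes\Psi''$ of two evolutions with some bonds switched off and some unitaries inserted. Hence $\EQ\|\Psi'\|_2\|\Psi''\|_2\le1$.

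Among the edges of $\Gamma$, select at least $cr$ that are horizontal or vertical, have no common vertex, and are not in the top row. Each of them improves the bound.

A selected vertical edge requires at least one Dyson factor, which restricts its series to mass at most $C\tau$. For a selected horizontal edge at site $x$, the terms with a Dyson factor on one of the two adjacent bonds also have mass at most $C\tau$. In the remaining term, site $x$ is isolated for a time $\tau$. It contributes $\frac12(P\otimes P)(1-S_{\{x\}})$, where $P$ is its one-site propagator. If $a_1,\dots,a_q$ are the eigenvalues of $(L+L^*)/2$, the singular values of $P$ are $s_i=\exp(a_iY-a_i^2\tau)$, with $Y$ a centred Gaussian of variance $\tau$. For $i\ne j$,
\[
\EQ[s_is_j]=e^{-(a_i-a_j)^2\tau/2}\le e^{-\gamma^2\tau/2}.
\]
Expand this contribution too in products $u\otimes u'$. Its coefficients have mean mass at most $Ce^{-\gamma^2\tau/2}$, and they depend on noise that appears nowhere else in the term.

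The contribution of $\Gamma$ is therefore at most $C^r(C\tau+Ce^{-\gamma^2\tau/2})^{cr}$, once the bracket is below $1$. Choose $\tau$ small and then $\gamma_0$ large, so that this is at most $4^{-r}$. Summing over $\Gamma$ bounds \eqref{eq:wedge} by $CN2^{-k_+}$.

Finally, $\rho(t)$ has the same spectrum as $\Psi^*\Psi/\|\Psi\|_2^2$, which is a $\mathbb P$-martingale. By concavity, $\sqrt{1-\tr\rho(t)^2}$ is a supermartingale. This extends the estimate to all $t$. Since $V(\rho)\le1-\tr\rho^2$, the maximal inequality and the Borel--Cantelli lemma give the almost sure bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:transition}]
The self-adjoint part of $\sqrt\kappa\,e^{-i\theta}B$ is $\sqrt\kappa\cos\theta\,B$. For large $\kappa$, Theorem \ref{thm:fast} applies when $\theta$ is near $0$. The reference model $(h,\sqrt\kappa B)$ satisfies \textbf{C}, and \eqref{eq:close} holds when $\theta$ is near $\pi/2$.
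\end{proof}

It remains to check the examples announced in the introduction.

\begin{prop}
Assumption \textbf{C} holds in each of the following cases.
\begin{enumerate}
\item The $iB_j$ generate $\mathfrak{su}(q)$, and $h$ is not a sum of one-site operators.
\item $q=2$, $p=1$, $B=\sigma^z$, and $h=J\sigma^z\otimes\sigma^z+\frac g2(\sigma^x\otimes1+1\otimes\sigma^x)$ with $Jg\ne0$.
\end{enumerate}
\end{prop}
\begin{proof}
In the second case, $i[H_{\mathbb Z},\sigma_0^z]$ is a non-zero multiple of $\sigma_0^y$. So in both cases $\mathfrak g$ contains all one-site self-adjoint operators. For such operators $P_0,P_1'$ on sites $0$ and $1$, it then contains
\[
[P_1',[P_0,H_{\mathbb Z}]]=[P_1',[P_0,h]].
\]
This operator lies in the tensor product of the two spaces of traceless one-site operators. It is non-zero for some $P_0,P_1'$, because $h$ is not a sum of one-site terms. That tensor product is irreducible under $\mathfrak{su}(q)\oplus\mathfrak{su}(q)$, so all its self-adjoint elements belong to $\mathfrak g$.
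\end{proof}

Several questions are left open. The threshold $\epsilon_0$ given by the proof is very small, and we do not show that there is a single critical phase $\theta$. The bound \eqref{eq:slow} controls the purification time, but not the Lyapunov exponent as $t\to\infty$ at fixed $N$. Proposition \ref{prop:smooth} is strong enough only in one dimension. Finally, the proof relies on the unitary part of the back-action, so it does not cover weak, purely self-adjoint measurement operators.

\begin{thebibliography}{99}\small

\bibitem{BCA} Y. Bao, S. Choi, E. Altman, Theory of the phase transition in random unitary circuits with measurements, Phys. Rev. B 101, 104301 (2020).

\bibitem{BG} A. Barchielli, M. Gregoratti, \emph{Quantum Trajectories and Measurements in Continuous Time: The Diffusive Case}, Springer (2009).

\bibitem{BFPP} T. Benoist, M. Fraas, Y. Pautrat, C. Pellegrini, Invariant measure for stochastic Schr\"odinger equations, Ann. Henri Poincar\'e 22 (2021).

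\bibitem{BGP} T. Benoist, L. Greggio, C. Pellegrini, Exponentially fast selection of sectors for quantum trajectories beyond non-demolition measurements, arXiv:2407.18864.

\bibitem{BPT} T. Benoist, C. Pellegrini, F. Ticozzi, Exponential stability of subspaces for quantum stochastic master equations, arXiv:1512.00732.

\bibitem{BAGG} M. Bompais, N. H. Amini, J. P. Garrahan, M. Gu\c{t}\u{a}, The rate of purification of quantum trajectories, arXiv:2601.14023.

\bibitem{BHH} F. Brand\~ao, A. Harrow, M. Horodecki, Local random quantum circuits are approximate polynomial-designs, Commun. Math. Phys. 346 (2016).

\bibitem{CGB} H.-C. Cheng, L. Gao, M. Berta, Quantum broadcast channel simulation via multipartite convex splitting, preprint (2023).

\bibitem{CW} P. Colomer, A. Winter, Decoupling by local random unitaries without simultaneous smoothing, and applications to multi-user quantum information tasks, preprint (2023).

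\bibitem{FHH} L. Fidkowski, J. Haah, M. B. Hastings, How dynamical quantum memories forget, Quantum 5, 382 (2021).

\bibitem{FA} Y. Fuji, Y. Ashida, Measurement-induced quantum criticality under continuous monitoring, Phys. Rev. B 102, 054302 (2020).

\bibitem{GH} M. J. Gullans, D. A. Huse, Dynamical purification phase transition induced by quantum measurements, Phys. Rev. X 10, 041020 (2020).

\bibitem{HHKL} J. Haah, M. B. Hastings, R. Kothari, G. H. Low, Quantum algorithm for simulating real time evolution of lattice Hamiltonians, Proc. FOCS (2018).

\bibitem{HHWY} P. Hayden, M. Horodecki, A. Winter, J. Yard, A decoupling approach to the quantum capacity, Open Syst. Inf. Dyn. 15 (2008).

\bibitem{JYVL} C.-M. Jian, Y.-Z. You, R. Vasseur, A. W. W. Ludwig, Measurement-induced criticality in random quantum circuits, Phys. Rev. B 101, 104302 (2020).

\bibitem{LCF} Y. Li, X. Chen, M. P. A. Fisher, Quantum Zeno effect and the many-body entanglement transition, Phys. Rev. B 98, 205136 (2018).

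\bibitem{LR} E. H. Lieb, D. W. Robinson, The finite group velocity of quantum spin systems, Commun. Math. Phys. 28 (1972).

\bibitem{MK} H. Maassen, B. K\"ummerer, Purification of quantum trajectories, IMS Lecture Notes Monogr. Ser. 48 (2006).

\bibitem{MHM} M. McGinley, W. W. Ho, D. Malz, Measurement-induced entanglement and complexity in random constant-depth 2D quantum circuits, arXiv:2410.23248.

\bibitem{MH} K. Mochizuki, R. Hamazaki, Measurement-induced spectral transition, arXiv:2406.18234.

\bibitem{NSY} B. Nachtergaele, R. Sims, A. Young, Quasi-locality bounds for quantum lattice systems I, J. Math. Phys. 60, 061101 (2019).

\bibitem{NVH} A. Nahum, S. Vijay, J. Haah, Operator spreading in random unitary circuits, Phys. Rev. X 8, 021014 (2018).

\bibitem{SRN} B. Skinner, J. Ruhman, A. Nahum, Measurement-induced phase transitions in the dynamics of entanglement, Phys. Rev. X 9, 031009 (2019).

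\bibitem{SHEF} R. Suzuki, J. Haferkamp, J. Eisert, P. Faist, Quantum complexity phase transitions in monitored random circuits, Quantum 9, 1627 (2025).

\bibitem{Villani} C. Villani, \emph{Hypocoercivity}, Mem. Amer. Math. Soc. 202 (2009).

\bibitem{VP} T. Vovk, H. Pichler, Entanglement-optimal trajectories of many-body quantum Markov processes, Phys. Rev. Lett. 128, 243601 (2022).

\end{thebibliography}
\end{document}
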